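\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\lessapprox}

\begin{document}
\title[Restriction of toral eigenfunctions]
{Restriction of toral eigenfunctions to hypersurfaces with curvatures of both signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension a normalized eigenfunction of frequency $\lambda$ on the flat torus has $L^2$ norm $O(\lambda^\epsilon)$ on any smooth hypersurface of non-zero Gauss--Kronecker curvature. The principal curvatures may have any signs. Up to the factor $\lambda^\epsilon$, this is the upper bound conjectured by Bourgain and Rudnick for such hypersurfaces. With no assumption on the curvature, we lower the exponent $1/4$ of Burq, G\'erard and Tzvetkov to $1/8+\epsilon$.
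\end{abstract}

\maketitle

\section{Introduction and statements}

Let $\varphi$ be a Laplace eigenfunction of frequency $\lambda$ on a compact Riemannian manifold, and let $\Sigma$ be a smooth hypersurface. A theorem of Burq, G\'erard and Tzvetkov \cite{BGT} says that
\begin{equation}\label{BGT}
 \|\varphi\|_{L^2(\Sigma)}\ll\lambda^{1/4}\|\varphi\|_2 .
\end{equation}
The exponent drops to $1/6$ when the second fundamental form of $\Sigma$ is definite \cite{BGT,Hu}. Spherical harmonics show that neither exponent can be lowered in general.

On the torus $\TT^d=\R^d/\Z^d$ an eigenfunction has the form
\[
 \varphi(x)=\sum_{n\in\vE}\widehat\varphi(n)e(n\cdot x),
 \qquad \vE=\Z^d\cap\lambda S^{d-1},\quad e(t)=e^{2\pi it},
\]
and one expects no growth at all. For $d=2,3$ and real analytic $\Sigma$ of non-zero curvature, Bourgain and Rudnick \cite{BR1,BR2} proved that $\|\varphi\|_{L^2(\Sigma)}\asymp\|\varphi\|_2$ for large $\lambda$. They conjectured that this holds in every dimension, and that the upper bound needs no curvature \cite[Conjecture 1.9]{BR2}. For $d\ge4$ and positive curvature, \cite{BR1} gives an exponent smaller than $1/6$.

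Since then, Hezari and Rivi\`ere \cite{HR} have treated a density one subsequence of an eigenbasis, and Huang and Zhang \cite{HZ} have treated rational hyperplanes. For arbitrary hyperplanes and $d\ge4$, Zhang and Zhu \cite{ZZ} obtained the exponent $1/8+\epsilon$. Recently Demeter \cite{De} proved the uniform upper bound for the elliptic paraboloid in $\TT^4$ and indicated how to reach $\TT^5$. He notes that his method does not extend directly to higher dimensions or to principal curvatures of mixed signs. For mixed signs and $d\geq4$ we know of no earlier improvement of \eqref{BGT} that applies to all eigenfunctions.

Our main result gives the conjectured exponent for every dimension and signature. Hypersurfaces are compact and may have a boundary.

\begin{theorem}\label{thm 1}
Let $d\ge3$ and let $\Sigma\subset\TT^d$ be a smooth hypersurface whose Gauss--Kronecker curvature vanishes nowhere. Then for every $\epsilon>0$, all eigenfunctions with $\lambda\ge1$ satisfy
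\[
 \|\varphi\|_{L^2(\Sigma)}\ll_{\Sigma,\epsilon}\lambda^{\epsilon}\|\varphi\|_2 .
\]
\end{theorem}

Without curvature we halve the exponent in \eqref{BGT}. Say that $\Sigma$ has \emph{contact at most $q$ with lines} if the restriction of a local defining function of $\Sigma$ to any line vanishes to order at most $q$ at points of $\Sigma$.

\begin{theorem}\label{thm 2}
Let $d\ge3$ and let $\Sigma\subset\TT^d$ be any smooth hypersurface. Then
\[
 \|\varphi\|_{L^2(\Sigma)}\ll_{\Sigma,\epsilon}\lambda^{1/8+\epsilon}\|\varphi\|_2 .
\]
If $\Sigma$ has contact at most $q\geq2$ with lines, then $1/8$ may be replaced by $(q-2)/(8q-4)$.
\end{theorem}

These results fall short of the full conjecture. We do not remove the factor $\lambda^\epsilon$, we do not reach the exponent $0$ without curvature, and we prove no lower bound.

The proofs use no estimates for lattice points in caps, only Poisson summation. They apply equally to any flat torus, and to sums over the frequencies with $\bigl||n|-\lambda\bigr|\le1/\lambda$.

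In \S2 we reduce matters to pairs of waves that graze $\Sigma$. In \S3, Poisson summation expresses their size through an average of Schr\"odinger propagators, one for each period $k\in\Z^d$. Dispersion in the direction normal to $\Sigma$ then gives Theorem~\ref{thm 2}, and with it the definite case $q=2$. For mixed signs this loses a power of $\lambda$ along asymptotic directions. In \S4 we show that rays in those directions, reflected repeatedly from the periodic copies of $\Sigma$, are strongly unstable. The surviving rays are confined to Lipschitz graphs of codimension two, and this recovers the loss.

Several ideas are borrowed. The broad--narrow decomposition is that of Bourgain and Guth \cite{BG}. The use of Poisson summation is an operator version of the classical lattice point method \cite{Hl}. Estimating long products through the instability of reflected rays follows Ikawa \cite{Ik} and Nonnenmacher and Zworski \cite{NZ}. Lemma~\ref{split} adapts the diagonal scaling of robust control theory \cite{Do,BFT}.

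\section{Reduction to a bilinear estimate}

\subsection{Induction on the size of the cap}
Fix a small $\epsilon>0$, take $\lambda$ large, and put
\[
 D=d-1,\qquad A=\lambda^\epsilon,\qquad \delta=A^{-5}.
\]
Implied constants may depend on $\Sigma$ and $\epsilon$. We write $X\la Y$ if $X\ll A^CY$ with $C$ depending only on $d$. A quantity is \emph{negligible} if it is $O_M(\lambda^{-M})$ for every $M$. Fix an integer $J\ge3$ with $\delta^J\le\lambda^{-2}$, and with $J\ge q$ when $q$ is given.

The hypotheses on $\Sigma$ persist on a slightly larger hypersurface, so we may ignore the boundary. Let $a$ be a bump function on $\Sigma$, supported in a ball of radius $\delta$, whose derivatives of order $j$ are $O_j(\delta^{-j})$. Let $N(R)$ be the least constant such that
\[
 \|a\varphi\|_{L^2(\Sigma)}^2\le N(R)\|\varphi\|_2^2
\]
whenever the frequencies of $\varphi$ lie in a cap $\vE\cap B(\lambda\omega,R)$ with $|\omega|=1$. Put $\mathcal M=1$ for Theorem~\ref{thm 1}. Put $\mathcal M=\lambda^{1/4}$ and $\mathcal M=\lambda^{(q-2)/(4q-2)}$ for the two parts of Theorem~\ref{thm 2}.

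\begin{proposition}\label{induction}
There is $C=C(d)$ such that for $A^{30}\le R\le\lambda/A$,
\[
 N(R)\ll (\log\lambda)\,N(R/A)+A^C\mathcal M .
\]
\end{proposition}

This implies both theorems. Indeed $N(R)\ll R^d\la1$ for $1\le R\le A^{30}$, so at most $1/\epsilon$ iterations give $N(\lambda/A)\la\mathcal M$. We cover the sphere by $\la1$ caps and $\Sigma$ by $\la1$ patches, and then rename $\epsilon$.

We now prove the proposition. Fix a cap and $\varphi$ with $\|\varphi\|_2=1$, and let $\nu_0$ be the unit normal at the centre of the patch.

Suppose first that $|\omega\cdot\nu_0|\ge1/10$. A difference $n-n'$ of points of the cap is nearly orthogonal to $\omega$, so its component tangent to $\Sigma$ is $\gg|n-n'|$ throughout the patch. Hence
\[
 \int_\Sigma a^2e((n-n')\cdot x)\ll_M(1+\delta|n-n'|)^{-M},
\]
and Schur's test gives $\|a\varphi\|^2_{L^2(\Sigma)}\la1$.

From now on $|\omega\cdot\nu_0|<1/10$. Choose orthonormal coordinates $(v,z)$, with $z=(y,w)\in\R^{d-2}\times\R$, centred at the patch. The $v$-axis points along $\omega$, and the $w$-axis along the projection of $\nu_0$ to $\omega^\perp$. Then $\Sigma$ is a graph $w=\psi(v,y)$, all derivatives of $\psi$ are bounded, and
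\[
 |\nabla_y\psi|\ll\delta\qquad\text{for }|(v,y)|\ll\delta .
\]
The dual coordinates are $\xi=(\xi_1,u)$ with $u=(u',u_d)$. We continue to write $\Z^d$ for the rotated lattice.

\subsection{Wave packets on the hypersurface}
For $x=(v,y)$ in the support of $a$, let $\ell(x)$ be the largest of the numbers $\ell=\delta,\delta/2,\delta/4,\dots$ for which
\begin{equation}\label{ell}
 R\ell^j|\partial_v^j\psi(x)|\le1,\qquad 2\le j\le J .
\end{equation}
To each value $\ell$ that occurs we attach
\[
 \rho=\frac1{R\ell},\qquad \kappa=\frac1{R\ell^2}=\frac\rho\ell=R\rho^2 .
\]
Since $\ell(x)\gg R^{-1/2}$, we have
\[
 R^{-1}\le\rho\ll R^{-1/2}\ll\ell\le\delta,\qquad R^{-1}\le\kappa\ll1 .
\]

For each $\ell$, tile the $(v,y)$-space by boxes of size $\ell\times\rho\times\dots\times\rho$. Keep the boxes $Q$ that contain a point $x_Q=(v_Q,y_Q)$ of the support of $a$ with $\ell(x_Q)=\ell$. Put
\[
 z_Q=(y_Q,\psi(x_Q)),\qquad \alpha_Q=\partial_v\psi(x_Q),\qquad \sigma_Q=\nabla_y\psi(x_Q).
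\]
Subtract from $\psi$ its linear Taylor polynomial at $x_Q$, multiply by $R$, and rescale $2Q$ to unit size. The resulting function has bounded derivatives of all orders. For the pure $v$-derivatives this follows from \eqref{ell}, Taylor's formula and $R\delta^J\le1$. For the others it follows from $R\ell\rho=1$ and $R\rho^2\ll1$.

Let $\chi_Q$ be a standard bump function equal to $1$ on $Q$ and supported in $2Q$. A \emph{packet} is a pair $H=(Q,\eta)$ with
$\eta=(\eta_1,\eta')\in\frac1{2\ell}\Z\times(\frac1{2\rho}\Z)^{d-2}$. Its coefficient is
\[
 c_H(\varphi)=|Q|^{-1/2}\int a\chi_Q\,\varphi(v,y,\psi(v,y))\,e(-\eta_1v-\eta'\cdot y)\,dv\,dy .
\]
Parseval's identity on the boxes $2Q$ gives
\begin{equation}\label{frame}
 \|a\varphi\|^2_{L^2(\Sigma)}\ll\sum_H|c_H(\varphi)|^2\ll(\log\lambda)\|a\varphi\|^2_{L^2(\Sigma)} .
\end{equation}
Write $U_H(\xi)$ for the coefficient of the plane wave of frequency $\xi$, so that $c_H(\varphi)=\sum_n\widehat\varphi(n)U_H(n)$. For $|u|\ll R$, integration by parts gives
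\begin{equation}\label{U}
 |U_H(\xi)|\ll_M|Q|^{1/2}\bigl(1+\ell|\xi_1+u_d\alpha_Q-\eta_1|+\rho|u'+u_d\sigma_Q-\eta'|\bigr)^{-M}.
\end{equation}
We say that $H$ \emph{sees} $\xi$ if the quantity in parentheses is at most $A$. Unseen frequencies contribute negligibly to the sum in \eqref{frame}. We call $Q$, and each packet on it, \emph{glancing} if
\begin{equation}\label{glancing}
 R/\lambda\le A^4\rho\qquad\text{and}\qquad|\alpha_Q|\le A^4\rho .
\end{equation}

\begin{lemma}\label{three}
If $H$ sees three points of the cap whose last coordinates differ pairwise by at least $R/(dA)$, then $H$ is glancing.
\end{lemma}

\begin{proof}
Put $\nu=(-\alpha_Q,-\sigma_Q,1)$. Any two of the points satisfy
\[
 n-n'=\zeta\nu+\bigl(O(A/\ell),O(A/\rho),0\bigr),\qquad|\zeta|\gg R/A .
\]
Since $(n-n')\cdot(n+n')=0$, it follows that
\begin{equation}\label{pair}
 |\nu\cdot(n+n')|\ll A^2(\lambda\rho+R\ell).
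\end{equation}
Subtracting two such estimates gives the same bound for $\nu\cdot(n-n')$, which equals $\zeta|\nu|^2+O(AR\ell)$. Thus $R\ll A^3(\lambda\rho+R\ell)$. As $A^3\ell\le A^{-2}$, we get $R\ll A^3\lambda\rho$. Finally $\nu\cdot(n+n')=-\alpha_Q(n_1+n_1')+O(R)$ and $n_1,n_1'\ge\lambda/2$, so \eqref{pair} gives $|\alpha_Q|\ll A^3\rho$.
\end{proof}

Tile the $u$-space by cubes $\tau$ of side $R/(dA)$ and write $\varphi=\sum\varphi_\tau$ accordingly. Each $\varphi_\tau$ has its frequencies in a cap of radius $R/A$. The cubes form $O(A)$ layers according to $u_d$. Call two cubes \emph{separated} if their layers are neither equal nor adjacent.

A packet sees frequencies from $O(1)$ cubes in each layer. If it is not glancing, it sees only $O(1)$ layers, by Lemma~\ref{three}. Comparing each seen cube with the one for which $|c_H(\varphi_\tau)|$ is largest, we obtain, up to negligible errors,
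\[
 |c_H(\varphi)|^2\ll\sum_\tau|c_H(\varphi_\tau)|^2
 +A^2\sum_{\tau^+,\tau^-\text{ separated}}|c_H(\varphi_{\tau^+})c_H(\varphi_{\tau^-})| .
\]
The second sum is needed only for glancing $H$ that see points of the cap. By \eqref{frame}, the first sum contributes $O((\log\lambda)N(R/A))$ in total. There are $\la1$ separated pairs. We fix one and write $\varphi^\pm=\varphi_{\tau^\pm}$.

\subsection{The glancing boxes}
Divide the glancing boxes into $O(\log\lambda)$ classes by fixing
\begin{itemize}
\item the length $\ell$;
\item the signs of $\partial_v^j\psi(x_Q)$ for $2\le j\le J$, counting $0$ as positive;
\item if $\ell<\delta$, an index $2\le j_0\le J$ with $R(2\ell)^{j_0}|\partial_v^{j_0}\psi(x_Q)|>1$.
\end{itemize}
Below, $\Delta$ denotes the difference of two values of a quantity.

\begin{lemma}\label{class}
The base points of any two boxes of one class satisfy
\begin{align}
 |\Delta w|&\ll\delta|\Delta y|+\rho,\label{lip1}\\
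 |\nabla_y\partial_v\psi(0)\cdot\Delta y|&\ll\kappa|\Delta v|+\delta|\Delta y|+A^4\rho .\label{lip2}
\end{align}
Moreover, if $|\Delta y|\ll\rho$ then $|\Delta v|\ll A^4\ell$.
\end{lemma}

\begin{proof}
We use an approximate form of Thom's lemma. Let the base points be $x=(v,y)$ and $\tilde x=(\tilde v,\tilde y)$. Put $r=|\Delta y|$ and $f=\psi(\cdot,y)$, and let $I$ be the interval between $v$ and $\tilde v$, so that $|I|\ll\delta$.

We claim that for $1\le j\le J$ the values of $f^{(j)}$ on $I$ lie within $O(r+\delta^{J+1-j})$ of the interval spanned by $\partial_v^j\psi(x)$ and $\partial_v^j\psi(\tilde x)$. This is clear for $j=J$. If it holds for $j+1$, then $f^{(j+1)}$ has constant sign on $I$ up to $O(r+\delta^{J-j})$. So $f^{(j)}$ is monotone up to $O(\delta r+\delta^{J+1-j})$. Its endpoint values are within $O(r)$ of the two given numbers, and the claim follows.

Taking $j=1,2$ gives $|f'|\ll A^4\rho+r$ and $|f''|\ll\kappa+r$ on $I$. The first bound and $|\nabla_y\psi|\ll\delta$ give \eqref{lip1}. The second gives $|f'(\tilde v)-f'(v)|\ll\kappa|\Delta v|+\delta r$. Since
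\[
 \partial_v\psi(\tilde x)-f'(\tilde v)=\nabla_y\partial_v\psi(0)\cdot(\tilde y-y)+O(\delta r),
\]
\eqref{lip2} follows from \eqref{glancing}.

The last assertion is trivial if $\ell=\delta$. Otherwise, for $r\ll\rho$, the claim gives $|f^{(j_0)}|\gg\rho\ell^{1-j_0}$ on $I$. Hence $\sup_I|f'|\gg\rho(|I|/\ell)^{j_0-1}$, and so $|I|\ll A^4\ell$.
\end{proof}

Fix a class, and with it $\ell,\rho,\kappa$. Let $\cH$ be the set of packets on its boxes that see some point of the cap. For these, \eqref{glancing} gives $\eta_1=\lambda+O(A^4/\ell)$, and also $|\eta'|\ll R$. By Lemma~\ref{class},
\begin{equation}\label{few}
 \text{each $\rho$-cube in $y$ and each $\eta'$ carry $\la1$ packets of $\cH$.}
\end{equation}
In particular $\#\cH\la\lambda^d$. It remains to estimate
\[
 \mathcal I=\sum_{H\in\cH}|c_H(\varphi^+)c_H(\varphi^-)| .
\]
Proposition~\ref{induction} follows from either of the bounds
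\begin{equation}\label{goal}
 \mathcal I\la\mathcal M\qquad\text{or}\qquad\mathcal I\la N(R/A)^{1/2},
\end{equation}
in the second case because $A^CN^{1/2}\le N+A^{2C}$.

\section{Proof of Theorem~\ref{thm 2}}

\subsection{Poisson summation}
On the cap, $\xi_1=\lambda-|u|^2/2\lambda+O(R^4/\lambda^3)$, and \eqref{glancing} gives $R^4/\lambda^3\ll A^8R/\lambda$. Put
\[
 T=\frac{\lambda}{A^9R},\qquad\text{so that}\qquad T\ge\frac1{A^{13}\rho}\ge1 .
\]
Let $\Phi\ge0$ be a Schwartz function with $\Phi\ge1$ on $[-1,1]$ and $\widehat\Phi$ supported in $[-1,1]$.

Tile the $u$-space by cubes $\theta$ of side $1/\rho=R\ell$, and write $Rp_\theta=R(p_\theta',p_{\theta,d})$ for the centre of $\theta$. Let $\chi_\theta$ be a standard real bump function equal to $1$ on $\theta$ and supported in $2\theta$. Let $\Theta^\pm$ be the set of $\theta$ that meet $\tau^\pm$. Then $|p_\theta|\ll1$, and
\begin{equation}\label{sep}
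 |p_{\theta,d}-p_{\tilde\theta,d}|\gg1/A\qquad(\theta\in\Theta^+,\ \tilde\theta\in\Theta^-).
\end{equation}
The non-negative function
\[
 W^\pm(\xi)=\Phi\bigl(T(\xi_1-\lambda+|u|^2/2\lambda)\bigr)\sum_{\theta\in\Theta^\pm}\chi_\theta(u)^2
\]
is at least $1$ on the frequencies of $\varphi^\pm$. Define Hermitian matrices, indexed by $\cH$, by
\[
 G^\pm(H,H')=\sum_{n\in\Z^d}W^\pm(n)U_H(n)\overline{U_{H'}(n)} .
\]
By duality, for every $\cS\subset\cH$,
\begin{equation}\label{gram}
 \sum_{H\in\cS}|c_H(\varphi^\pm)|^2\le\|1_\cS G^\pm1_\cS\| .
\end{equation}

We omit the sign $\pm$ when it plays no role. Poisson summation gives $G=\sum_{k\in\Z^d}G_k$, where
\[
 G_k(H,H')=\int W(\xi)U_H(\xi)\overline{U_{H'}(\xi)}\,e(k\cdot\xi)\,d\xi,\qquad G_k^*=G_{-k}.
\]
Write $k=(s,b)\in\R\times\R^D$ and $t=sR/\lambda$. Integration in $\xi_1$ shows that $G_k=0$ unless $|s|\le2T$, and then $|t|\le 2A^{-9}$. Substituting $\xi_1=\lambda+r/T-|u|^2/2\lambda$ gives
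\begin{equation}\label{Gk}
 G_k(H,H')=\frac1T\int\Phi(r)\,e\bigl(s(\lambda+r/T)\bigr)\sum_{\theta\in\Theta}\langle V_kf_{H,\theta},f_{H',\theta}\rangle\,dr .
\end{equation}
Here $f_{H,\theta}\in L^2(\R^D)$ is the function
\[
 f_{H,\theta}(z)=\int\chi_\theta(u)\,U_H(\lambda+r/T-|u|^2/2\lambda,u)\,e(-z\cdot u)\,du,
\]
and $V_k$ is the unitary operator that inserts the factor $e(b\cdot u-s|u|^2/2\lambda)$ in such an integral. All our estimates will be uniform in $r$.

On $2Q$ we have $|(y,\psi)-z_Q|\ll\rho$ and $|v|R/\lambda\ll\rho$, by \eqref{glancing}. So for $|u|\ll R$ the derivatives of order $j$ of
\[
 u\mapsto e(-z_Q\cdot u)\,U_H(\lambda+r/T-|u|^2/2\lambda,u)
\]
are $O_j(|Q|^{1/2}\rho^j)$. As $|Q|=\rho^D/\kappa$, it follows that
\begin{equation}\label{packet}
 |f_{H,\theta}(z)|\ll_M\kappa^{-1/2}\rho^{-D/2}(1+|z-z_Q|/\rho)^{-M}.
\end{equation}
By \eqref{U}, the norm of $f_{H,\theta}$ is negligible unless
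\begin{equation}\label{tube}
 |p_\theta'+p_{\theta,d}\,\sigma_Q-\eta'/R|\le A\ell .
\end{equation}
We write $\theta\sim H$ when \eqref{tube} holds. Integration by parts in $u$ shows that $\langle V_kf_{H,\theta},f_{H',\theta}\rangle$ is negligible, and rapidly decreasing in $b$, unless
\begin{equation}\label{link}
 |z_{Q'}-z_Q-b+tp_\theta|\le A(\rho+|t|\ell).
\end{equation}
We say that $\theta$ \emph{links $H$ to $H'$ for $k$} if $\theta\sim H$, $\theta\sim H'$ and \eqref{link} holds. Entries of $G_k$ between unlinked packets are negligible.

In particular, we may restrict $k$ to the set $\mathcal K$ on which $|s|\le2T$ and $|b|\le1$. Each unit interval of $s$ accounts for $O(1)$ elements of $\mathcal K$. Therefore
\begin{equation}\label{sum}
 \frac1T\sum_{k\in\mathcal K}\min\Bigl(\frac1{|t|},\frac1\rho\Bigr)
 \ll\frac1{T\rho}+\frac{\lambda\log\lambda}{RT}\la1 .
\end{equation}

\subsection{Dispersion between Lipschitz graphs}
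Let $P$ be an orthogonal projection in $\R^D$. Call a set \emph{$P$-thin} if any two of its points satisfy
\[
 |P\Delta z|\le A^{-2}|\Delta z|+A^6\rho .
\]
The sets we shall meet are not smooth. The next lemma shows that a small Lipschitz constant is enough for the usual dispersive bound.

\begin{lemma}\label{lipschitz}
Let $P$ have rank $c$, and let $E,E'$ be the $A\rho$-neighbourhoods of two $P$-thin subsets of the ball $|z|\le1/2$. If $k\in\mathcal K$ and $|t|\ge\kappa$, then
\[
 \|1_{E'}V_k1_E\|\la(\kappa/|t|)^{c/2}.
\]
\end{lemma}

\begin{proof}
Write $\R^D=\R^j\times\R^c$, with $P$ the projection to the second factor. In a thin set choose a maximal subset whose first coordinates are $A^8\rho$-separated. It is the graph of a $4A^{-2}$-Lipschitz map, which extends to $\R^j$ by Kirszbraun's theorem. Thus $E$ and $E'$ lie within vertical distance $O(A^6\rho)$ of the graphs of $1/A$-Lipschitz maps $g,g':\R^j\to\R^c$.

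Put $h=|s|/\lambda=|t|/R$, so that $R^{-2}\le h\le1$ and $\rho^2/h=\kappa/|t|$. Up to complex conjugation and unimodular factors in each variable separately, the kernel of $V_k$ is $h^{-D/2}e(z\cdot z'/h)$. For $f$ supported in $[-1,1]^j$ put
\begin{gather*}
 F(x,x^*)=\int e\bigl((x\cdot y+x^*\cdot g(y))/h\bigr)f(y)\,dy,\\
 I(f)=\sup_{x^*_0\in\R^c}\int|F(x,g'(x)+x_0^*)|^2(1+|x|)^{-j-1}\,dx .
\end{gather*}
Slicing $E$ and $E'$ into vertical translates of the two graphs, we see that it suffices to prove
\begin{equation}\label{I}
 I(f)\la h^j\|f\|_2^2 .
\end{equation}
This is trivial if $j=0$, so let $j\ge1$.

Put $K=\lfloor A\rfloor$. Suppose that $f$ is supported in a cube of side $r\ge Kh$, and let $f_i$ be its restrictions to the $K^j$ subcubes of side $r/K$. We claim that
\begin{equation}\label{step}
 I(f)\le C_d\sum_iI(f_i).
\end{equation}
We may absorb $x_0^*$ into $g'$. Put $r_0=h/r$ and $\phi(x^*)=r_0^{-c}(1+|x^*|/r_0)^{-c-1}$. The function $F(x,\cdot)$ has its spectrum in a ball of radius $O(1/r_0)$, so $|F(x,\cdot)|^2\ll|F(x,\cdot)|^2*\phi$.

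Tile $\R^j$ by cubes $B$ of side $Kr_0\le1$, with centres $x_B$. On $B$ the map $g'$ varies by $O(r_0)$, whence
\[
 \int_B|F(x,g'(x))|^2dx\ll\int\phi(x^*-g'(x_B))\int_B|F(x,x^*)|^2\,dx\,dx^* .
\]
For fixed $x^*$, the functions $F_i(\cdot,x^*)$ attached to the $f_i$ have their spectra in disjoint cubes of side $1/(Kr_0)$. Multiplying by a band-limited majorant of $1_B$ and using Plancherel's theorem gives
\[
 \int_B|F(x,x^*)|^2dx\ll\sum_i\int|F_i(x,x^*)|^2\Bigl(1+\frac{|x-x_B|}{Kr_0}\Bigr)^{-4d}dx .
\]
Since $|g'(x)-g'(x_B)|\le|x-x_B|/K$, we have
\[
 \sum_B\frac{\phi(x^*-g'(x_B))}{(1+|x_B|)^{j+1}}\Bigl(1+\frac{|x-x_B|}{Kr_0}\Bigr)^{-4d}
 \ll\frac{\phi(x^*-g'(x))}{(1+|x|)^{j+1}} .
\]
These three estimates prove \eqref{step}.

After $O(1/\epsilon)$ applications of \eqref{step} the cubes have side less than $Kh$. For these, the Cauchy--Schwarz inequality gives $I(f_i)\ll(Kh)^j\|f_i\|_2^2$, and \eqref{I} follows.
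\end{proof}

\subsection{The contribution of one period}

\begin{proposition}\label{one}
Let $k\in\mathcal K$.

i) We have $T\|G_k\|\la\kappa^{-1}+\min(1/|t|,1/\rho)$.

ii) Let $|t|\ge\kappa$, let $\cS,\cS'\subset\cH$, and let $P$ have rank $c$. Suppose that for each $\theta\in\Theta$ both of the sets
\[
 \{z_Q:H\in\cS,\ \theta\sim H\},\qquad\{z_Q:H\in\cS',\ \theta\sim H\}
\]
are $P$-thin. Then $T\|1_\cS G_k1_{\cS'}\|\la\kappa^{-1}(\kappa/|t|)^{c/2}$.
\end{proposition}

\begin{proof}
We first count the cubes $\theta$ that link a given $H$ to some packet. For two such cubes, \eqref{link} and \eqref{lip1} give
\[
 |t||\Delta p_d|\ll\delta|t||\Delta p|+A(\rho+|t|\ell),
\]
while \eqref{tube} gives $|\Delta p'|\ll\delta|\Delta p_d|+A\ell$. Hence $|\Delta p|\ll A(\ell+\rho/|t|)$. The points $p_\theta$ are bounded and $\ell$-separated, and they lie within $A\ell$ of a line. So the number of cubes is $\la n_k$, where
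\[
 n_k=1+\min(\kappa/|t|,1/\ell).
\]
The same holds for links ending at a given packet.

Let $\beta,\beta'$ be unit vectors supported in $\cS,\cS'$ respectively, where $\cS=\cS'=\cH$ in part (i). Put $g_\theta=\sum\beta_Hf_{H,\theta}$, summed over those $H\in\cS$ that $\theta$ links to some packet. Define $g'_\theta$ from $\beta'$ in the same way, using links that end in $\cS'$. Up to a negligible error,
\[
 \sum_{H,H'}\beta_H\overline{\beta'_{H'}}\sum_\theta\langle V_kf_{H,\theta},f_{H',\theta}\rangle
 =\sum_\theta\langle V_kg_\theta,g'_\theta\rangle .
\]
By \eqref{few} and \eqref{tube}, each $\rho$-cube in $y$ carries $\la1$ packets with $\theta\sim H$. So \eqref{packet} and the count above give
\[
 \sum_\theta\|g_\theta\|_2^2+\sum_\theta\|g'_\theta\|_2^2\la n_k/\kappa .
\]
Since $V_k$ is unitary, (i) follows from \eqref{Gk}. In case (ii) we have $n_k\le2$. By \eqref{packet}, $g_\theta$ and $g_\theta'$ are negligible outside the $A\rho$-neighbourhoods of the two thin sets, so Lemma~\ref{lipschitz} applies.
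\end{proof}

Call $k\in\mathcal K$ \emph{long} if $|t|>\kappa/\delta$. By \eqref{glancing}, a long $k$ has $|s|\ge1$ and $|t|\ge\rho$. Put
\[
 L^\pm=\sum_{k\text{ long}}G_k^\pm .
\]
These matrices are Hermitian. For the other $k\in\mathcal K$ we have $\kappa^{-1}\la\min(1/|t|,1/\rho)$. So Proposition~\ref{one}(i) and \eqref{sum} give
\begin{equation}\label{short}
 \|G^\pm-L^\pm\|\la1 .
\end{equation}

We can now prove Theorem~\ref{thm 2}. By \eqref{lip1}, the set of all the $z_Q$ is thin for the projection to the $w$-axis. Proposition~\ref{one}(ii) with $c=1$ gives
\[
 \|L^\pm\|\la\frac1T\sum_{k\text{ long}}(\kappa|t|)^{-1/2}\la\kappa^{-1/2}.
\]
By \eqref{gram}, \eqref{short} and the Cauchy--Schwarz inequality,
\[
 \mathcal I\la\kappa^{-1/2}=\ell R^{1/2}.
\]
The first inequality in \eqref{glancing} says that $\ell R^2\le A^4\lambda$. Therefore $\ell R^{1/2}\le(\ell R^2)^{1/4}\la\lambda^{1/4}$.

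If $\Sigma$ has contact at most $q$ with lines, then $\sum_{1\le j\le q}|\partial_v^j\psi|\gg1$ by compactness. On a glancing box the term $j=1$ is $o(1)$, so \eqref{ell} gives $\ell\ll R^{-1/q}$. With $\gamma=(q-2)/(4q-2)$ we obtain
\[
 \ell R^{1/2}=(\ell R^2)^\gamma(\ell R^{1/q})^{1-\gamma}\la\lambda^\gamma .
\]
In both cases $\mathcal I\la\mathcal M$, which is \eqref{goal}. \qed

\section{The case of non-zero curvature}

We now prove Theorem~\ref{thm 1}. The loss $\kappa^{-1/2}$ above occurs when $\omega$ is close to an asymptotic direction. We shall not improve the bound for $\|L^+\|$ or $\|L^-\|$. Instead we show that the two matrices cannot be large on the same packets.

If there is no long $k$, then \eqref{short} already gives $\mathcal I\la1$. So we may assume that $\kappa\le\delta$. The Hessian of $\psi$ is non-degenerate, so $|\nabla\partial_v\psi|\gg1$. Since $|\partial_v^2\psi(x_Q)|\le\kappa$, it follows that
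\[
 \nabla_y\partial_v\psi(0)=\mu\,\mathbf e,\qquad|\mathbf e|=1,\quad\mu\asymp1 .
\]
This is our only use of the curvature. Let $P$ be the projection to the plane in $z$-space spanned by $\mathbf e$ and the $w$-axis, and put $P^\perp=1-P$. By Lemma~\ref{class}, any two boxes of our class satisfy
\begin{equation}\label{narrow}
 |P\Delta z|\ll\kappa|\Delta v|+\delta|\Delta z|+A^4\rho .
\end{equation}

\subsection{Chains of reflections}
Fix long periods $k_0,\dots,k_{m-1}$, with parameters $t_0,\dots,t_{m-1}$. Let $\Theta_0,\Theta_1,\dots$ be equal to $\Theta^+$ and $\Theta^-$ alternately. A \emph{chain} is a sequence of packets $H_i$ and cubes $\theta_i\in\Theta_i$ such that $\theta_i$ links $H_i$ to $H_{i+1}$ for $k_i$. It describes a ray that is reflected from successive periodic copies of $\Sigma$.

\begin{lemma}\label{chain}
Fix $H_m$, an index $1\le j\le m$, and a cube $\theta\in\Theta_{j-1}$. Consider the packets $H_j$ with $\theta\sim H_j$ that can be continued by a chain $H_j,\theta_j,\dots,H_m$. Their points $z_Q$ form a $P$-thin set.
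\end{lemma}

\begin{proof}
Take two such chains, and put $\theta_{j-1}=\theta$ in both. Write $z_i,v_i,\sigma_i$ for the data of $H_i$, and $p_i=p_{\theta_i}$. Let $\Delta$ be the difference between the two chains, and put
\[
 Z_i=|\Delta z_i|,\qquad X_i=|\Delta p_i|,\qquad Y=A^4\ell .
\]
Thus $X_{j-1}=0$ and $Z_m=0$.

Let $j\le i<m$. As $\rho=\kappa\ell\le|t_i|\ell$, \eqref{link} gives
\begin{equation}\label{flight}
 |\Delta z_{i+1}-\Delta z_i+t_i\Delta p_i|\le|t_i|Y .
\end{equation}
Both $\theta_{i-1}$ and $\theta_i$ satisfy \eqref{tube} for $H_i$. This is the law of reflection:
\[
 p_i'-p_{i-1}'+\zeta_i\sigma_i=O(A\ell),\qquad\zeta_i=p_{i,d}-p_{i-1,d}.
\]
By \eqref{sep}, $1/A\ll|\zeta_i|\ll1$. Subtract the laws for the two chains, use $|\sigma_i|\ll\delta$, and insert
\[
 \Delta\sigma_i=\mu\,\Delta v_i\,\mathbf e+O(\delta|\Delta v_i|+Z_i).
\]
With $\zeta_i$ taken from the first chain, the result is
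\[
 \Delta p_i'-\Delta p_{i-1}'+\zeta_i\bigl(\mu\,\Delta v_i\,\mathbf e+O(\delta|\Delta v_i|+Z_i)\bigr)
 =O\bigl(\delta(X_i+X_{i-1})+Y\bigr).
\]
The component along $\mathbf e$ gives
\[
 |\Delta v_i|\ll A(X_i+X_{i-1}+Y)+Z_i .
\]
Inserting this in the other components, and in \eqref{narrow}, we find
\begin{align}
 |P^\perp\Delta p_i|&\ll X_{i-1}+A\delta X_i+Z_i+Y,\label{side}\\
 |P\Delta z_i|&\ll A\kappa(X_i+X_{i-1}+Y)+\delta Z_i .\label{block}
\end{align}

We show by downward induction on $i$ that, for a suitable constant $C_0$,
\begin{equation}\label{cone}
 |P\Delta z_i|\le C_0A(\delta Z_i+\kappa X_{i-1}+\kappa Y),\qquad j\le i\le m .
\end{equation}
This is trivial for $i=m$. Assume it for $i+1$. We have $\kappa\le\delta|t_i|$, and $Z_{i+1}\le Z_i+|t_i|(X_i+Y)$ by \eqref{flight}. Therefore
\[
 |P\Delta z_{i+1}|\le C_0A\delta\bigl(Z_i+2|t_i|(X_i+Y)\bigr).
\]
For large $\lambda$ we have $C_0A\delta\le1/10$, and \eqref{flight} then gives
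\[
 |P\Delta p_i|\le2Z_i/|t_i|+X_i/5+2Y .
\]
Adding \eqref{side} and absorbing the terms in $X_i$, we get
\[
 X_i\ll X_{i-1}+Z_i/|t_i|+Y
\]
with a constant independent of $C_0$. Insert this in \eqref{block} and use $\kappa/|t_i|\le\delta$. This proves \eqref{cone} for $i$, provided $C_0$ was chosen large enough.

For $i=j$, \eqref{cone} reads $|P\Delta z_j|\le C_0A^{-4}Z_j+C_0A^5\rho$, which proves the lemma.
\end{proof}

Replacing $k$ by $-k$ reverses a link. So the lemma also holds with the direction of the chain reversed.

\subsection{Long products}
We let matrices indexed by $\cH$ act on $\ell^2(\cH;\C^n)$, which does not change their norms. A \emph{diagonal contraction} is an operator that applies a contraction of $\C^n$ at each $H$.

\begin{proposition}\label{products}
There are an integer $m\geq1$ and a number $\Lambda\la1$ such that, for every $n$ and all diagonal contractions $B^\pm$,
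\[
 \|(B^+L^+B^-L^-)^m\|<\Lambda^{2m}.
\]
\end{proposition}

\begin{proof}
Take $m=\lceil1/\epsilon\rceil$. Expand the product as a sum over long periods $k_0,\dots,k_{2m-1}$, and consider the $(H_0,H_{2m})$ entry of one term. Let $\cS_j$ be the set of packets that occur in position $j$ of some chain from $H_0$ to $H_{2m}$.

Entries between unlinked packets are negligible, and the $B^\pm$ are diagonal. So, with a negligible error, we may replace each factor $G_{k_j}$ by $1_{\cS_j}G_{k_j}1_{\cS_{j+1}}$. Lemma~\ref{chain} applied to $\cS_{j+1}$, and its reverse applied to $\cS_j$, verify the hypothesis of Proposition~\ref{one}(ii) with $c=2$. Hence
\[
 \|1_{\cS_j}G_{k_j}1_{\cS_{j+1}}\|\la\frac1{T|t_j|}.
\]
Multiply these bounds and sum over the periods using \eqref{sum}. Every entry of the product then has norm $\ll A^{Cm}$, with $C$ depending only on $d$. The norm of the product is at most $\#\cH$ times this, and $\#\cH\la\lambda^d\le A^{dm}$.
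\end{proof}

\subsection{Splitting the packets}

\begin{lemma}\label{split}
Let $L^\pm$ be Hermitian matrices indexed by a finite set $\cH$, and suppose that the inequality of Proposition~\ref{products} holds for some $m$ and $\Lambda>0$, for every $n$ and all $B^\pm$. Then there is a partition $\cH=\cH^+\sqcup\cH^-$ with
\[
 \|1_{\cH^+}L^+1_{\cH^+}\|\le\Lambda,\qquad\|1_{\cH^-}L^-1_{\cH^-}\|\le\Lambda .
\]
\end{lemma}

\begin{proof}
Take $n=\#\cH$. For $f,g\in\ell^2(\cH;\C^n)$ with $\|f\|^2+\|g\|^2=1$, consider the pair of functions on $\cH$
\[
 \bigl(|L^+f|^2-\Lambda^2|g|^2,\ |L^-g|^2-\Lambda^2|f|^2\bigr).
\]
These pairs form a compact convex set. Indeed, it is a linear image of the set of pairs of positive semidefinite matrices $(ff^*,gg^*)$ of total trace $1$.

Suppose that one such pair is everywhere non-negative. Then $g\ne0$, and there are diagonal contractions with $\Lambda g=B^+L^+f$ and $\Lambda f=B^-L^-g$. So $\Lambda^2$ is an eigenvalue of $B^+L^+B^-L^-$, contrary to the hypothesis.

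The set is therefore strictly separated from the non-negative orthant. The separating functional has non-negative coefficients $(\gamma_1,\gamma_2)$, which we may perturb to be positive. Taking $g=0$ and then $f=0$, we obtain
\[
 \|\gamma_1^{1/2}L^+\gamma_2^{-1/2}\|\le\Lambda,\qquad\|\gamma_2^{1/2}L^-\gamma_1^{-1/2}\|\le\Lambda .
\]
Put $\varpi=(\gamma_1/\gamma_2)^{1/4}$. Conjugation by $(\gamma_1\gamma_2)^{1/4}$ shows that the Hermitian matrices $\varpi L^+\varpi$ and $\varpi^{-1}L^-\varpi^{-1}$ are similar to the two matrices just displayed. So they too have norm at most $\Lambda$. Take $\cH^+=\{\varpi\ge1\}$ and $\cH^-=\{\varpi<1\}$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm 1}. Apply Lemma~\ref{split} with the $\Lambda$ of Proposition~\ref{products}. By \eqref{gram} and \eqref{short},
\[
 \sum_{H\in\cH^+}|c_H(\varphi^+)|^2\la1,\qquad\sum_{H\in\cH^-}|c_H(\varphi^-)|^2\la1 .
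\]
On the other hand, \eqref{frame} gives $\sum_{H\in\cH}|c_H(\varphi^\pm)|^2\la N(R/A)$. The Cauchy--Schwarz inequality, applied on $\cH^+$ and on $\cH^-$, yields
\[
 \mathcal I\la N(R/A)^{1/2}.
\]
This is \eqref{goal}, so Proposition~\ref{induction} holds with $\mathcal M=1$. \qed

\end{document}
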